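\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\tl}{\widetilde}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

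\begin{document}
\title[Critical circle maps with real exponents]{A direct proof of hyperbolicity of renormalization for critical circle maps with real exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gorbovickis and Yampolsky proved that renormalization of analytic critical circle maps of bounded type has a hyperbolic global attractor when the critical exponent $\alpha$ is close to an odd integer. We give a short proof which does not use the integer case and works for every $\alpha>1$. It rests on the real a priori bounds and on one inequality: pulling back a vector field by the power map lowers its $H^{3/2}$ energy. Universality and $C^{1+\beta}$-rigidity follow for all $\alpha>1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha>1$ and $Q(x)=x|x|^{\alpha-1}$. An \emph{analytic critical circle map with exponent $\alpha$} is an orientation-preserving homeomorphism of $\bbT=\bbR/\bbZ$ which is a local analytic diffeomorphism except at $0$, where it has the form $\psi\circ Q\circ\phi$ with real conformal germs $\phi,\psi$ and $\phi(0)=0$. The maps $\theta\mapsto\theta+t-\frac1{2\pi}\sin2\pi\theta$ are examples with $\alpha=3$. In such families, the parameter intervals on which the rotation number imitates a given periodic continued fraction were observed to shrink at a rate that does not depend on the family. An explanation by renormalization was proposed in \cite{FKS,ORSS}. In the form given to it by Lanford \cite{La}, it consists of two assertions:
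\begin{enumerate}
\item the renormalization operator $\cR$ on commuting pairs has a global horseshoe attractor;
\item in a suitable Banach manifold this attractor is hyperbolic, with one unstable direction.
\end{enumerate}

For odd integers $\alpha$ they were proved by de~Faria, de~Melo and Yampolsky \cite{dF,FM1,FM2,Ya1,Ya2}, with the holomorphic methods that Sullivan \cite{Su} brought to the subject. For other exponents the map has no holomorphic extension at $0$. Gorbovickis and Yampolsky \cite{GY} nevertheless proved both assertions for bounded type and $\alpha$ close to an odd integer. They extend cylinder renormalization to multivalued maps, lift it to a space of decompositions, carry the hyperbolicity theorem of \cite{Ya1,Ya2} over to that space, and perturb $\alpha$. Their global statement also uses complex a priori bounds.

We prove the two assertions directly from the real a priori bounds. Commuting pairs and $\cR$ are defined in \S\ref{sec:prelim}.

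\begin{theorem}[{\bf Renormalization hyperbolicity}]\label{main1}
Let $A\subset(1,\infty)$ be a compact interval. There is a real-symmetric complex affine Banach space $\bM$ with the following property. For every $B\in\bbN$ there are $\cR$-invariant sets $\Lambda^\alpha_B\subset\bM$, $\alpha\in A$, of analytic commuting pairs with exponent $\alpha$, such that for all large $N$:
\begin{enumerate}[(i)]
\item The set $\bigcup_{\alpha\in A}\{\alpha\}\times\Lambda^\alpha_B$ is compact. On a neighborhood of it in $\bbC\times\bM$, the iterate $\cR^N$ extends to a real-symmetric analytic map $(\alpha,\zeta)\mapsto\cR_\alpha\zeta\in\bM$ with compact differential.
\item On $\Lambda^\alpha_B$ the operator $\cR$ is topologically conjugate to the shift on $\{1,\dots,B\}^\bbZ$. The pair coded by $(a_n)$ has rotation number $[a_0,a_1,\dots]$.
\item The set $\Lambda^\alpha_B$ is uniformly hyperbolic for $\cR_\alpha$, with a one-dimensional unstable direction. The real local stable manifold of $\zeta\in\Lambda^\alpha_B$ consists of all nearby pairs with the same rotation number as $\zeta$.
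\end{enumerate}
\end{theorem}

\begin{theorem}[{\bf Global attractor}]\label{main2}
For every $\alpha>1$ and $B\in\bbN$ there is $\lambda<1$ with the following property. If $\zeta$ is an analytic commuting pair with exponent $\alpha$ and of type bounded by $B$, and $\zeta'\in\Lambda^\alpha_B$ has the same rotation number, then
$$\dist(\cR^n\zeta,\cR^n\zeta')\le\lambda^n\quad\text{for all large }n.$$
\end{theorem}

Here $\dist$ is a uniform distance on fixed complex neighborhoods, see \S\ref{sec:attractor}. For the next statement, a family $f_t$ is called $C^1$ if $\phi_t$, $\psi_t$, and $f_t$ away from $0$, are analytic on fixed domains and are $C^1$ functions of $t$.

\begin{theorem}[{\bf Universality}]\label{main3}
Let $\alpha>1$, and let $\rho$ have a periodic continued fraction with period $p$. There is $\delta=\delta(\rho,\alpha)>1$ with the following property. Let $f_t$ be a $C^1$ family of analytic critical circle maps with exponent $\alpha$, such that $\partial_tf_t>0$ and $\rho(f_0)=\rho$. Let $\Delta_k\ni0$ be the interval of parameters for which $\rho(f_t)$ and $\rho$ share their first $pk$ partial quotients. Then $\delta^k|\Delta_k|$ has a finite positive limit.
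\end{theorem}

\begin{theorem}[{\bf Rigidity}]\label{main4}
Two analytic critical circle maps with the same exponent $\alpha>1$ and the same rotation number of type bounded by $B$ are $C^{1+\beta}$-conjugate, where $\beta=\beta(\alpha,B)>0$.
\end{theorem}

These correspond to Theorems 1.3--1.6 of \cite{GY}, without the restriction on $\alpha$. There is one difference of form. Our operator is the classical renormalization of pairs, while that of \cite{GY} is written in cylinder coordinates. We neither use nor repeat the construction of those coordinates. In \S\ref{sec:other} we show that hyperbolicity passes from our model to other analytic models of renormalization.

Let us describe the idea. A variation $\dot f$ of $f$ should be a stable direction when $\dot f=X\circ f-f'X$ for a vector field $X$ that is nearly linear at small scales around $0$. This equation says that $X$ equals its own pull-back by $f$, up to a regular term. We measure both sides with the M\"obius invariant quadratic form of order $3/2$. A diffeomorphism changes this form only by terms of lower order. The power map lowers it by a definite multiple of the squared $H^{1/2}$ seminorm of $X(x)/x$. That seminorm is therefore bounded, so the oscillations of $X(x)/x$ at successive scales are square summable. This forces exponential contraction.

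Several ingredients are borrowed. Almost commuting pairs were used by Mestel \cite{Me} and by Gaidashev and Yampolsky \cite{GaY}, who proved hyperbolicity of periodic orbits in that setting for $\alpha=3$. Cruz and Smania \cite{CS} separate the power map from the analytic factor in the unimodal case. Lemma~\ref{lem:bounds} is a version of the Schwarz lemma argument of \cite{Su,FM2}, and the expansion comes from positivity, as in \cite{Ya1}. The description of stable directions by infinitesimal conjugacies goes back to \cite{Ly,ALM}. Our energy is the Weil--Petersson form \cite{NV}, and it takes the place of the Teichm\"uller metric in \cite{Su}. The damping in \S\ref{sec:equation} imitates the limiting absorption principle (cf.~\cite{Mo}), and the step from summability to exponential decay is due to Datko \cite{Da}. We do not know of an earlier occurrence of the main inequality, Lemma~\ref{lem:power}.

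In \S\ref{sec:prelim} we recall the real bounds, and in \S\ref{sec:spaces} we define the space and the operator. The energy estimates occupy \S\ref{sec:energy} and \S\ref{sec:equation}. Hyperbolicity is proved in \S\ref{sec:hyperb}, and the global statements in \S\ref{sec:global}.

\section{Preliminaries}\label{sec:prelim}

We fix $A$ and $B$, and let $\alpha\in A$. An irrational number $[a_0,a_1,\dots]\in(0,1)$ is \emph{of type bounded by $B$} if all $a_n\le B$. The denominators of its convergents are $q_0=1$, $q_1=a_0,\dots$. The letter $C$ denotes constants which may change from line to line, and $\asymp$ means equality up to such a factor.

\subsection{Critical circle maps and real bounds}
The chart $x=\tan(\pi\theta/2)$ identifies $\bbR/2\bbZ$ with $\bbR\cup\{\infty\}$. It turns $\theta\mapsto\theta+1$ into $x\mapsto-1/x$, which commutes with $Q$. Hence $Q$ induces a homeomorphism $m$ of $\bbT$, whose only critical point is its fixed point $0$. A smooth change of variable equal to $\frac2\pi\arctan\phi$ near $0$ brings any analytic critical circle map to the form
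$$f=\psi\circ m,\qquad\psi\in\operatorname{Diff}^\infty_+(\bbT).$$
By a \emph{compact family} we mean a set of such maps, all of type bounded by $B$, for which $(\alpha,\psi)$ ranges over a compact subset of $A\times\operatorname{Diff}^\infty_+(\bbT)$.

Put $\theta_j=f^j(0)$, and let $I_n$ be the closest return arc between $0$ and $\theta_{q_n}$. The dynamical partition $\cP_n$ of $\bbT$ consists of the \emph{long} atoms $f^j(I_{n-1})$, $0\le j<q_n$, and the \emph{short} atoms $f^j(I_n)$, $0\le j<q_{n-1}$. Two short atoms are never adjacent, and at most $B+1$ long atoms are consecutive.

\begin{theorem}[{\bf Real bounds}]\label{thm:real}
There is $K=K(A)$ such that for every compact family, all $f$ in it, and all $n$ larger than a constant depending on the family:
\begin{enumerate}[(a)]
\item the ratio of the lengths of adjacent atoms of $\cP_n$ is at most $K$;
\item for $1\le i\le j\le q_n$, the distortion of $f^{j-i}$ on $f^i(I_{n-1})$ is at most $K$.
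\end{enumerate}
\end{theorem}

This is the theorem of Herman and \'Swi\c{a}tek \cite{He,Sw}; see \cite[\S3]{FM1} and \cite{EFG} for real exponents and for the universality of $K$. The constants in the proof depend on $f$ only through those of the cross-ratio inequality and the Koebe principle. These are controlled by $A$ and the $C^3$ norms of $\psi^{\pm1}$, which gives the uniformity. By (a), the mesh of $\cP_n$ decays exponentially, while $|I_n|\ge K^{-n}/C$.

We also use a classical fact about a family of circle homeomorphisms:
\begin{itemize}
\item[(M)] if the lift of some iterate increases strictly with the parameter at every point, then each irrational rotation number of the lifts occurs at most once.
\end{itemize}

\subsection{Commuting pairs and their renormalization}

\begin{definition}
A \emph{pair} $\zeta=(\eta,\xi)$ with exponent $\alpha$ consists of increasing homeomorphisms
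$$\eta\colon[0,1]\to[-b,c],\qquad\xi\colon[-b,0]\to[c,1],\qquad b>0,\quad0<c<1.$$
They are analytic with positive derivative away from $0$, and near $0$ they have the form $\eta=\hat F\circ Q\circ\phi$, $\xi=\hat G\circ Q\circ\phi$ with real conformal germs $\hat F,\hat G,\phi$ and $\phi(0)=0$. The pair is \emph{commuting} if the germs $\xi\circ\hat F$ and $\eta\circ\hat G$ coincide, and \emph{almost commuting} if they have the same derivative at $0$. It is \emph{pure} if one can take $\phi=\mathrm{id}$.
\end{definition}

A pair defines a homeomorphism $g_\zeta$ of the circle obtained by identifying the ends of $[-b,1]$. We define $\rho(\zeta)$ by writing the rotation number of $g_\zeta$ as $1/(1+\rho(\zeta))$. If $\rho(\zeta)=[a_0,a_1,\dots]$ is irrational, then $\eta^{a_0+1}(1)<0<\eta^{a_0}(1)$. Whenever these inequalities hold, the \emph{renormalization} $\cR\zeta$ is the pair of first return maps
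$$\bigl(\eta^{a_0}\circ\xi|_{[-b,0]},\ \eta|_{[0,\eta^{a_0}(1)]}\bigr),$$
conjugated by $x\mapsto-x/b$. Its rotation number is $[a_1,a_2,\dots]$. The two compositions of the return maps are $\eta^{a_0}\circ(\xi\circ\eta)$ and $\eta^{a_0}\circ(\eta\circ\xi)$. So $\cR$ preserves commutation and almost commutation, and it clearly preserves purity.

For $f=\psi\circ m$ and large $n$, let $\cR^nf$ denote $(f^{q_n}|_{I_{n-1}},f^{q_{n-1}}|_{I_n})$, written in the chart $x$ and rescaled linearly so that $I_{n-1}$ becomes $[0,1]$. This is a pure commuting pair, except that it is only smooth. Its rotation number is $[a_n,a_{n+1},\dots]$.

\section{The functional spaces}\label{sec:spaces}

\subsection{The space of almost commuting pairs}
A pure pair can be written uniquely as
\begin{equation}\label{eq:pair}
\eta(x)=-b+(b+c)F(x^\alpha),\qquad\xi(x)=1-(1-c)G(|x/b|^\alpha),
\end{equation}
where $F,G$ are increasing analytic diffeomorphisms of $[0,1]$. By the chain rule, it is almost commuting exactly when
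\begin{equation}\label{eq:b}
b^{\alpha-1}=\frac{F'(1)\,G'(0)}{F'(0)\,G'(1)}.
\end{equation}
Thus $F$, $G$ and $c$ are free coordinates on the set of pure almost commuting pairs.

\begin{definition}
Let $U_r$ be the complex $r$-neighborhood of $[0,1]$. The affine Banach space $\bM_r$ consists of the triples $(F,G,c)$, where $c\in\bbC$ and $F,G$ are bounded holomorphic functions on $U_r$ fixing $0$ and $1$. It carries the supremum norm.
\end{definition}

Given $\alpha$, we identify pairs with real points of $\bM_r$ by \eqref{eq:pair} and \eqref{eq:b}. When $c$ increases and $F,G$ are fixed, $b$ does not change, and $\eta,\xi$ increase strictly except at $0$. So (M) applies to $g_\zeta$ along each line in the direction $e=\partial/\partial c$.

\subsection{From pairs to circle maps}\label{sec:glue}
Let $\zeta$ be a pure commuting pair. Glue the ends of $[-b,c]$ by the germ of $\xi$ at $-b$. The map equal to $\eta\circ\xi$ on $[-b,0]$ and to $\eta$ on $[0,c]$ is a homeomorphism of the resulting circle. It is a local diffeomorphism away from $0$. In the chart at $c$ it equals $\xi\circ\hat F\circ Q$ to the right of $0$ and $\eta\circ\hat G\circ Q$ to the left. Identify the circle with $\bbT$ by a $C^\infty$ diffeomorphism $h$ equal to $-\frac2\pi\arctan x$ near $0$. We obtain a map $f_\zeta=\psi_\zeta\circ m$ with $\psi_\zeta$ smooth, $\rho(f_\zeta)=\rho(\zeta)$, and $\cR^nf_\zeta=\cR^n\zeta$ for large $n$.

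For a nearby almost commuting pair $\zeta_1=(\eta_1,\xi_1)$, with a nearby exponent, replace the lift of $h$ by
$$h+\chi\cdot(h\circ\xi_1-h\circ\xi),$$
where $\chi$ is a cutoff function with small support, equal to $1$ near $-b$. This respects the new gluing and does not change $h$ near $0$. Now $\psi_{\zeta_1}$ is a $C^1$ diffeomorphism of $\bbT$ whose restriction to $[0,1]$ is smooth and depends smoothly on $\zeta_1$. It is smooth on $\bbT$ if $\zeta_1$ commutes.

Finitely many such local choices turn a compact set of pure commuting pairs of type bounded by $B$ into a compact family. Let $\bV$ be the space of real $C^1$ functions on $\bbT$ which are $C^4$ on $[0,1]$, with the norm of $C^4[0,1]$. The derivative of $\psi_\zeta$ along a real tangent vector $w$ is a function $v\in\bV$. It depends linearly on $w$, and $\|v\|_\bV\le C\|w\|$.

\subsection{The renormalization operator}
Let $\cK$ be the set of all $(\alpha,\zeta)$ such that $\alpha\in A$ and $\zeta$ is a pure commuting pair of type bounded by $B$, with $F,G$ univalent on $U_{3r}$. By the Koebe theorem these $F,G$ form a compact set, and the bound on the type keeps $c$ away from $0$ and $1$. Hence $\cK$ is compact in $A\times\bM_r$. Convergence in $\cK$ is therefore equivalent to convergence of $\alpha,c$ and uniform convergence of $F,G$ on $[0,1]$. We often omit $\alpha$ from the notation.

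\begin{lemma}\label{lem:bounds}
One can choose $r=r(A)>0$ so that the following holds.
\begin{enumerate}[(i)]
\item Let $s>0$, and let $S\subset A\times\bM_s$ be a compact set of commuting pairs of type bounded by $B$. For all large $n$ we have $\cR^nS\subset\cK$, and $\cR^n$ extends to a bounded analytic map from a complex neighborhood of $S$ to $\bM_{2r}$. For $(\eta,\xi)\in\cR^nS$, the function $\eta^{-1}$ continues analytically to $(-b,1)$, and its derivative tends to $\infty$ at $1$.
\item If the maps $f_k$ belong to a compact family and $n_k\to\infty$, then a subsequence of $\cR^{n_k}f_k$ converges uniformly to an element of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ belong to a compact family. In case (i) take $f=f_\zeta$ and work in the coordinate $x\in[-b,c]$. Let $T\ni0$ be the open arc between $\theta_{q_n-q_{n-1}}$ and $\theta_{q_{n-1}}$. It contains $J=f^{q_n}(I_{n-1})$ and none of $\theta_1,\dots,\theta_{q_n-1}$. The components of $T\setminus J$ are $f^{q_n-q_{n-1}}(I_{n-1})$ and $f^{q_{n-1}}(I_n)$, and by the real bounds they are commensurable with $J$. As one sees for a rotation, the arcs $T_j=f^{-j}(T)$, $0\le j\le q_n$, have bounded intersection multiplicity, and each meets a bounded number of atoms of $\cP_n$. Hence
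\begin{equation}\label{eq:sum}
|T_{q_n}|\asymp|I_{n-1}|,\qquad\sum|T_j|^2\to0\quad\text{as }n\to\infty.
\end{equation}

Up to affine maps, the factor $F$ of $\cR^nf$ is the inverse of $H=Q\circ f^{-q_n}$ on $J$. On $T$, the map $H$ is a composition of maps of two kinds: the root $Q^{-1}$ on intervals not containing $0$, and diffeomorphisms from a compact set, on intervals whose squared lengths have sum $o(1)$. In case (i) the latter are the inverses of $\hat F$ and $\eta\circ\hat G$, and they are holomorphic on neighborhoods of fixed size.

On each interval $(x_1,x_2)$ in this chain use the coordinate
$$\ell(z)=\log\frac{z-x_1}{x_2-z}.$$
It maps the plane, slit along the rest of $\bbR$, onto the strip $|\Im\ell|<\pi$. A root becomes a real univalent self-map of this strip. By the Schwarz lemma it increases neither $|\Im\ell|$ nor distances on $\bbR$. A diffeomorphism $g$ adds to $\ell$ the function
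$$L(z,x_1)-L(z,x_2),\qquad\text{where }L(z,x)=\log\frac{g(z)-g(x)}{z-x}.$$
Since $\partial_z\partial_xL$ is bounded, this function is a real constant up to $O(|x_2-x_1|^2)$. The estimate holds for real $\ell$, and in case (i) it holds for $|\Im\ell|\le3\pi/4$.

In case (i) it follows that the disk with diameter $T$, which is $\{|\Im\ell|<\pi/2\}$, stays in $\{|\Im\ell|<3\pi/4\}$ along the whole chain. So $H$ is univalent on this disk. Since $J$ lies well inside $T$, the Koebe theorem makes $F$ univalent on $U_{3r}$, with $r$ depending only on $A$. The same is true of $G$, which is a rescaled restriction of the preceding $F$. All intermediate points of the compositions defining $F,G$ on $U_{3r}$ lie within $o(1)$ of the real intervals, and off the cuts of the branches of $Q$. So these compositions remain defined and bounded on $U_{2r}$ under small complex perturbations of $(\alpha,\zeta)$, and they depend analytically on the perturbation. Finally, the endpoint $\theta_{q_{n-1}}$ of $T$ is a critical value of $f^{q_n-1}$, so $H'\to\infty$ there. After rescaling this endpoint is $1$.

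In case (ii), replace each diffeomorphism by the corresponding translation in $\ell$. By \eqref{eq:sum}, $H$ differs on $T$ by $o(|H(J)|)$ from a map univalent on the disk. So, along a subsequence, $F$ and $G$ converge uniformly on a real neighborhood of $[0,1]$ to maps univalent on $U_{3r}$. By the real bounds we may assume that $b$ and $c$ converge in $(0,\infty)$ and $(0,1)$. The commutation relation holds on a real neighborhood of $0$ of fixed size, so it passes to the limit, as does the bound on the type.
\end{proof}

\begin{definition}
Put $\bM=\bM_r$. Let $\Lambda=\Lambda_B^\alpha$ be the set of pairs with exponent $\alpha$ which lie on a bi-infinite $\cR$-orbit in $\cK$. For large $N$, let $\cR_\alpha$ be the extension of $\cR^N$ given by Lemma~\ref{lem:bounds} with $S=\cK$.
\end{definition}

The inclusion $\bM_{2r}\subset\bM_r$ is compact, so Theorem~\ref{main1}(i) holds. Moreover, $\cR$ is a homeomorphism of $\Lambda$. Indeed, for $\zeta\in\Lambda$ the second map of $\cR\zeta$ determines $\eta$ up to a dilation, by analytic continuation. The first singularity of $\eta^{-1}$ to the right of $-b$ is at $1$, and this fixes the dilation. Then $\eta$ determines $a_0$, and $\eta^{a_0}\circ\xi$ determines $\xi$.

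\section{The energy of a vector field}\label{sec:energy}

We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s$ on $\bbT$ or on $\bbR/2\bbZ$. Recall that $H^{1/2}\subset L^p$ for all $p<\infty$, and that
$$\|X\|_{1/2}^2\asymp\|X\|_0^2+[X]_\bbT^2,\qquad[X]_J^2=\iint_{J\times J}\frac{|X(x)-X(y)|^2}{|x-y|^2}\,dx\,dy.$$
For a real vector field $X=\sum X_ne^{2\pi in\theta}$ on $\bbT$ put
$$E(X)=\sum_{n\in\bbZ}|n|(4n^2-1)|X_n|^2,\qquad\tl X=\frac X{\sin\pi\theta},\qquad g^*X=\frac{X\circ g}{g'}.$$
In the chart $x$ the field $X\partial_\theta$ equals $\pi\tl X\cdot x\partial_x$. The function $\tl X$ lives on $\bbR/2\bbZ$ and changes sign under $\theta\mapsto\theta+1$, so its mean is zero.

\begin{lemma}\label{lem:power}
Let $Z\in H^{3/2}$ and $Z(0)=0$. Then $Y=m^*Z$ belongs to $H^{3/2}$, $Y(0)=0$, and
$$\|\tl Z\|_{1/2}^2\le C\bigl(E(Z)-E(Y)\bigr),\qquad\|\tl Y\|_{1/2}\le C\|\tl Z\|_{1/2},$$
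where $C$ depends only on $A$.
\end{lemma}

\begin{proof}
The only distributions in $H^{-3/2}$ supported at $0$ are the multiples of the Dirac mass. So smooth fields vanishing near $0$ are dense among the fields considered, and it suffices to treat them.

Write $Z$ in the chart $x$ as $xw(x)\partial_x$. Let $\cD(w)$ be the Dirichlet integral of the harmonic extension of $w$ to the upper half-plane. By conformal invariance, $\cD(w)\asymp\|\tl Z\|^2_{1/2}$. From here on we omit absolute constant factors. The form $E$ is the Weil--Petersson form $\sum|k|(k^2-1)|Z_k|^2$ of the lift of $Z$ to $\bbR/2\bbZ$, and its M\"obius invariance gives
$$E(Z)=\cD\bigl((xw)'\bigr).$$
Indeed, let $V$ be the holomorphic part of the field. By Plancherel's theorem in the disk and in the half-plane, both sides equal the squared hyperbolic $L^2$ norm of $V'''dz^2$. This quadratic differential does not depend on the projective chart.

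Put $w_\pm(t)=w(e^t)\pm w(-e^t)$. Separation of variables in the strip $0<\Im\log x<\pi$ gives
$$\cD(w)=\sum_\pm\int d_\pm(k)|\hat w_\pm(k)|^2dk,\qquad d_+=k\tanh\frac{\pi k}2,\quad d_-=k\coth\frac{\pi k}2.$$
Passing from $w$ to $(xw)'$ multiplies $\hat w_\pm$ by $1+ik$. Pulling back by $Q$ replaces $w_\pm(t)$ with $w_\pm(\alpha t)/\alpha$, and hence replaces any weight $d(k)$ with $\alpha^{-3}d(\alpha k)$. Since $d_\pm(\alpha k)\le\alpha^2d_\pm(k)$, the second inequality follows. We also get
$$E(Z)-E(Y)=\sum_\pm\int_0^\infty k^3\bigl(\gamma_\pm(k)-\gamma_\pm(\alpha k)\bigr)|\hat w_\pm(k)|^2dk,$$
where $\gamma_+=(1+k^{-2})\tanh\frac{\pi k}2$ and $\gamma_-=(1+k^{-2})\coth\frac{\pi k}2$. It remains to check that
$$k^3\bigl(\gamma_\pm(k)-\gamma_\pm(\alpha k)\bigr)\ge\tfrac12(1-\alpha^{-2})\,d_\pm(k)\qquad(k>0).$$
For $\gamma_-$ this holds because $\coth$ decreases. For $\gamma_+$, the inequality $\sinh\pi k\ge\pi k(1+k^2)$ gives
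$$-\gamma_+'(k)=\frac{\tanh(\pi k/2)}{k^3}\left(2-\frac{\pi k(1+k^2)}{\sinh\pi k}\right)\ge\frac{\tanh(\pi k/2)}{k^3}.$$
Integrate this from $k$ to $\alpha k$, using that $\tanh$ increases.
\end{proof}

\begin{lemma}\label{lem:diffeo}
For $\psi$ in a compact subset of $\operatorname{Diff}^\infty_+(\bbT)$ and $X\in H^{3/2}$,
$$E(\psi^*X)\le E(X)+C\|X\|_{1/2}^2.$$
\end{lemma}

\begin{proof}
We may assume that $X$ is smooth. Put $\psi_s=(1-s)\,\mathrm{id}+s\psi$ and $Z=\psi_s^*X$. Then $\|Z\|_{1/2}\le C\|X\|_{1/2}$, and $\partial_sZ=VZ'-V'Z$ with $V=\partial_s\psi_s/\psi_s'$. Therefore
$$\partial_s\sum_n|n|^3|Z_n|^2=2\pi i\sum_{k,n}\bigl(|k|^3(2n-k)-|n|^3(2k-n)\bigr)V_{k-n}Z_n\overline{Z_k}.$$
If $kn\ge0$, the bracket equals $\pm(k-n)^3(k+n)$. If $kn<0$, it is $O(|k-n|^4)$. In both cases its modulus is at most $C|k-n|^4(1+|k|)^{1/2}(1+|n|)^{1/2}$. By the Cauchy--Schwarz inequality the sum is bounded by $C\|Z\|_{1/2}^2\sum_jj^4|V_j|$. Integrate in $s$, and note that $E(Z)=4\sum|n|^3|Z_n|^2+O(\|Z\|^2_{1/2})$.
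\end{proof}

\section{The linearized conjugacy equation}\label{sec:equation}

\begin{proposition}\label{prop:equation}
For each $f=\psi\circ m$ in a compact family there is a linear map $v\mapsto(t,X)$ from $\bV$ to $\bbR\times H^{1/2}$ such that
$$X\circ f-f'X=v\circ m+t\quad\text{a.e.},\qquad\|\tl X\|_{1/2}\le C\|v\|_\bV.$$
The constant $C$ depends only on the family.
\end{proposition}

\begin{proof}
We abbreviate $\|v\|_\bV$ to $\|v\|$. Put $u=(v\circ m-v(0))/f'$. In the chart $x$ this field is $x\,k(Q(x))\partial_x$, where $k$ is continuous and is $C^3$ on each side of $0$. So $u\in C^2$, $u(0)=0$, and $u'''=O(|\theta|^{\alpha-2})$ lies in $L^p$ for some $p>1$. By the Sobolev embedding theorem,
$$\|u\|_{5/2}+\|\tl u\|_{1/2}\le C\|v\|.$$

For $X\in H^{3/2}$ put
$$Z=\psi^*\bigl(X-X(\theta_1)\bigr),\qquad\cT X=m^*Z=\frac{X\circ f-X(\theta_1)}{f'}.$$
Since $Z(0)=0$, Lemmas~\ref{lem:power} and~\ref{lem:diffeo} show that $\cT$ is bounded on $H^{3/2}$, and
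\begin{equation}\label{eq:energy}
E(\cT X)+C^{-1}\|\tl Z\|^2_{1/2}\le E(X)+C\|X-X(\theta_1)\|_{1/2}^2.
\end{equation}
For $\frac12<\tau<1$ consider the damped equation $X=\tau\cT X-u$. It can be written as
\begin{equation}\label{eq:damped}
\tau X\circ f-f'X=v\circ m+t,\qquad t=\tau X(\theta_1)-v(0).
\end{equation}
We first estimate an arbitrary solution $X\in H^{3/2}$, uniformly for $\tau$ close to $1$.

\smallskip
\emph{Step 1: the constant $t$.} Suppose that $t>\max|v|$. Then \eqref{eq:damped} gives $X(\theta_1)>0$, and inductively $X(\theta_{j+1})\ge(f^j)'(\theta_1)X(\theta_1)$. This is impossible, because $X$ is bounded, while $(f^{q_n-1})'(\theta_1)\asymp|I_{n-1}|^{1-\alpha}\to\infty$ by the real bounds. The case $t<-\max|v|$ is symmetric. Hence $|t|+|X(\theta_1)|\le C\|v\|$.

\smallskip
\emph{Step 2: the energy cancels.} We have
$$E(\cT X)=\tau^{-2}E(X+u)\ge E(X+u)\ge E(X)-C\|X\|_{1/2}\|u\|_{5/2}.$$
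Together with \eqref{eq:energy} this gives
\begin{equation}\label{eq:gain}
\|\tl Z\|_{1/2}^2\le C\bigl(\|X\|_{1/2}^2+\|v\|^2\bigr).
\end{equation}

\emph{Step 3: the terms of lower order.} Fix a large $n$, and take $\tau$ so close to $1$ that $\tau^{-q_n}\le2$. Constants depending on $n$ are denoted by $C_n$. The images under $f$ of the atoms of $\cP_n$ tile $\bbT$. Their maximal length $\eps_n$ decays exponentially. Let $J=f^j(I)$ be one of them, where $I$ is $I_{n-1}$ or $I_n$, and $j\ge1$. The map $g=f^{j-1}\circ\psi$ sends $L=m(I)\ni0$ onto $J$. It is a diffeomorphism of bounded distortion between slightly larger open intervals $L'$ and $J'$. Iterating \eqref{eq:damped} and using Step 1, we get on $L'$
$$X\circ g=(\tau^{1-j}g'\sin\pi\theta)\,\tl Z+R,\qquad\|R\|_{C^1}\le C_n\|v\|.$$
Since $g'\asymp|J|/|L|$, the coefficient of $\tl Z$ is bounded by $C|J|$. Its derivative is bounded by $C_n$. A change of variable of bounded distortion changes $[\,\cdot\,]$ by a bounded factor, so
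\begin{align*}
\int_JX^2&\le C|J|^3\,\frac1{|L|}\int_L\tl Z^2+C_n\|v\|^2,\\
[X]^2_{J'}&\le C|J|^2\|\tl Z\|^2_{1/2}+C_n\bigl(\|\tl Z\|_0^2+\|v\|^2\bigr).
\end{align*}
The squares $J'\times J'$ cover a neighborhood of the diagonal, whose size is uniform in $f$ by compactness. So the rest of the integral $[X]^2_\bbT$ is at most $C_n\|X\|_0^2$. Summing over $J$, with $\sum|J|=1$, we obtain
\begin{align}
\|X\|_0^2&\le C\eps_n^2\max_L\frac1{|L|}\int_L\tl Z^2+C_n\|v\|^2,\label{eq:low}\\
\|X\|_{1/2}^2&\le C\eps_n\|\tl Z\|_{1/2}^2+C_n\bigl(\|\tl Z\|_0^2+\|v\|^2\bigr).\label{eq:high}
\end{align}

For a suitable $n$, \eqref{eq:gain} and \eqref{eq:high} give $\|\tl Z\|_{1/2}\le C(\|\tl Z\|_0+\|v\|)$. Since $H^{1/2}\subset L^4$, a small neighborhood of the zeros of $\sin\pi\theta$ contributes only a small multiple of $\|\tl Z\|_{1/2}$ to $\|\tl Z\|_0$. Elsewhere $|\tl Z|\le C|Z|$. Thus
\begin{equation}\label{eq:almost}
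\|\tl Z\|_{1/2}\le C(\|X\|_0+\|v\|).
\end{equation}
The average in \eqref{eq:low} is at most $C_p|L|^{-2/p}\|\tl Z\|^2_{1/2}$ for every $2\le p<\infty$, and $|L|\ge K^{-\alpha n}/C$. Choose $p$ so large that $\eps_n^2|L|^{-2/p}\to0$. Then \eqref{eq:almost} and \eqref{eq:low}, with a new large $n$, give $\|\tl Z\|_{1/2}\le C\|v\|$. Since $X=\tau m^*Z-u$, Lemma~\ref{lem:power} yields
\begin{equation}\label{eq:apriori}
\|\tl X\|_{1/2}\le C\|v\|.
\end{equation}

\emph{Step 4: existence.} By \eqref{eq:energy}, the bilinear form associated with $E$ satisfies
$$E(X-\tau\cT X,X)\ge E(X)-\tfrac\tau2\bigl(E(\cT X)+E(X)\bigr)\ge(1-\tau)E(X)-C\|X\|_1^2.$$
The inclusion $H^{3/2}\subset H^1$ is compact. So $1-\tau\cT$ is the sum of a coercive operator and a compact one, and is Fredholm of index zero. By \eqref{eq:apriori} with $v=0$ it is injective, hence invertible. The resulting linear maps $v\mapsto(t,\tl X)$ are bounded uniformly in $\tau$. Take their weak limit along an ultrafilter as $\tau\to1$. The fields $X$ converge in $L^2$, so \eqref{eq:damped} passes to the limit.
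\end{proof}

\section{Hyperbolicity of renormalization}\label{sec:hyperb}

Fix $\alpha$ and $N$. For $\zeta\in\Lambda$ put $\zeta_n=\cR_\alpha^n\zeta$, and let $D^n$ be the differential of $\cR^n_\alpha$ at $\zeta$. The pair $\zeta_n$ is the return pair of $\zeta$ to an interval $\Omega_n\ni0$, conjugated by a linear map $x\mapsto x/\lambda_n$. The lengths $|\Omega_n|\asymp|\lambda_n|$ decrease at least geometrically. All constants are uniform on $\Lambda$. We work with real tangent vectors; the complex statements follow by complexification.

\subsection{The stable direction}

\begin{lemma}\label{lem:stable}
For each $\zeta\in\Lambda$ there is a linear functional $t$ on the tangent space such that
$$\sum_{n\ge0}\|D^nw\|^2\le C\|w\|^2\quad\text{whenever }t(w)=0.$$
\end{lemma}

\begin{proof}
A tangent vector $w$ at $\zeta$ defines variations $\dot\eta,\dot\xi$ of the two maps, with $\dot\xi(0)=0$. Conjugation by dilations produces the variation $\Gamma_\zeta=(\eta-x\eta',\xi-x\xi')$. Put
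$$|w|_\zeta=\min_{s\in\bbR}\|(\dot\eta,\dot\xi)-s\Gamma_\zeta\|_{L^2[1/2,1]\times L^2[-b,-b/2]}.$$
This is continuous in $(\zeta,w)$. If it vanishes, then $(\dot\eta,\dot\xi)=s\Gamma_\zeta$ everywhere by analyticity. The value of the second component at $0$ shows that $s=0$, and so $w=0$. We claim that
\begin{equation}\label{eq:compact}
\|D^1w\|\le\tfrac12\|w\|+C|D^1w|_{\zeta_1}.
\end{equation}
Indeed, the images of unit vectors are bounded in the norm of $\bM_{2r}$, so they form a precompact set. If \eqref{eq:compact} failed for every $C$, a limit of such images would be a nonzero vector on which $|\cdot|$ vanishes.

Now let $v\in\bV$ correspond to $w$ as in \S\ref{sec:glue}, and let $(t(w),X)$ be given by Proposition~\ref{prop:equation} for $f=f_\zeta$. If $t(w)=0$, the variation of $f$ is $X\circ f-f'X$. By the chain rule, that of $f^j$ is $X\circ f^j-(f^j)'X$. On a fixed neighborhood $\Omega$ of $0$ write the field $X$ as $xW(x)\partial_x$, so that $[W]_\Omega\le C\|w\|$.

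For all but a bounded number of $n$ we have $\Omega_n\subset\Omega$. Up to a multiple of $\Gamma_{\zeta_n}$, which comes from the variation of $\lambda_n$, the variation of $\zeta_n=(\eta_n,\xi_n)$ is then
$$(X_n\circ\eta_n-\eta_n'X_n,\ X_n\circ\xi_n-\xi_n'X_n),\qquad X_n(x)=xW(\lambda_nx).$$
Subtracting a constant from $W$ also changes this by a multiple of $\Gamma_{\zeta_n}$. We subtract the mean of $W$ over $\Omega_n$ and get
$$|D^nw|_{\zeta_n}^2\le\frac C{|\Omega_n|^2}\iint_{\Omega_n\times\Omega_n}|W(x)-W(y)|^2\,dx\,dy.$$
The sum of $|\Omega_n|^{-2}$ over those $n$ for which $x,y\in\Omega_n$ is at most $C|x-y|^{-2}$. Hence $\sum|D^nw|^2_{\zeta_n}\le C\|w\|^2$. It remains to apply \eqref{eq:compact} to each $D^nw$ and sum the squares.
\end{proof}

\subsection{The unstable direction}
Let $\beta_n(w)$ be the derivative of the function $b$ from \eqref{eq:b} along $D^nw$. Recall that $e=\partial/\partial c$.

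\begin{lemma}\label{lem:unstable}
We have $|\beta_n(e)|\to\infty$, uniformly on $\Lambda$.
\end{lemma}

\begin{proof}
When $c$ increases, the points $-b$ and $1$ stay fixed, and $\eta,\xi$ do not decrease. So each point $g_\zeta^j(c)$ moves to the right with speed at least $(g_\zeta^j)'(c)$. The endpoints of $\Omega_n$ are two such points. They lie on opposite sides of $0$, so their motions change the modulus of their ratio, which is $b(\zeta_n)$, in the same direction. Near $0$ each return map has the form $g_\zeta^j\circ P\circ Q$, where $P=\xi\circ\hat F=\eta\circ\hat G$ and $P(0)=c$. Since $\zeta$ and $\zeta_n$ lie in $\cK$, we have $(g^j_\zeta)'(c)\asymp|\lambda_n|^{1-\alpha}$. Therefore $|\beta_n(e)|\ge|\lambda_n|^{-\alpha}/C$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}(iii)}\label{sec:splitting}
Let $E^s_\zeta$ be the space of vectors with bounded forward orbit. It contains $\ker t$ and does not contain $e$, so it equals $\ker t$ and has codimension one. These spaces are forward invariant. By Lemma~\ref{lem:stable}, the tails $s_k=\sum_{n\ge k}\|D^nw\|^2$ of a vector $w\in E^s_\zeta$ satisfy $s_k\le C(s_k-s_{k+1})$. Thus $E^s$ is contracted at a uniform exponential rate.

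Write $w=w^s+y_\zeta(w)e$ with $w^s\in E^s_\zeta$. Then
$$|\beta_n(w)-y_\zeta(w)\beta_n(e)|=|\beta_n(w^s)|\le C\bigl(\|w\|+|y_\zeta(w)|\bigr).$$
By Lemma~\ref{lem:unstable}, one large value of $n$ shows that the functionals $y_\zeta$ are uniformly bounded. Letting $n\to\infty$, we see that $y_\zeta$ is the uniform limit of $\beta_n/\beta_n(e)$. So $E^s_\zeta$ is closed and depends continuously on $\zeta$.

The numbers $\mu_n(\zeta)=y_{\zeta_n}(D^ne)$ form a multiplicative cocycle. Splitting off the stable component after each step, we find
$$D^ne=\mu_ne+\sum_{j<n}\mu_jw_{j,n},$$
where $w_{j,n}$ is the image of $(D_{\zeta_j}\cR_\alpha\,e)^s$ after $n-j-1$ more steps. These vectors are exponentially small in $n-j$, so $\|D^ne\|\le C\max_{j\le n}|\mu_j|$. By Lemma~\ref{lem:unstable} there is $n_1$ such that each $\zeta$ has $|\mu_j(\zeta)|\ge2$ for some $j\le n_1$. Since $\mu_1$ is bounded, concatenating such times gives $|\mu_n|\ge2^{n/n_1}/C$. Now apply the last display at the point $\zeta_{-n}$ and divide by $\mu_n(\zeta_{-n})$. As $n\to\infty$ the right side converges uniformly. The limit spans a continuous invariant line field $E^u$, which is complementary to $E^s$ and uniformly expanded.

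By the stable manifold theorem (see \cite{HP}, and \cite[\S2]{FMP} for non-invertible operators), through each $\zeta\in\Lambda$ passes a local stable manifold. It is a graph in the direction $e$ over a ball of fixed size in $E^s_\zeta$, and it is contracted at a uniform exponential rate. The orbits of its real points stay close to that of $\zeta$, so these points have rotation number $\rho(\zeta)$. Every real point near $\zeta$ lies on a line in the direction $e$ through one of them. By (M), no other point of that line has rotation number $\rho(\zeta)$.\qed

\section{Global attractor, universality and rigidity}\label{sec:global}

\subsection{Global attractor}\label{sec:attractor}

\begin{proof}[Proof of Theorem~\ref{main1}(ii)]
For $\mathbf a\in\{1,\dots,B\}^\bbZ$, let $\Lambda_{\mathbf a}$ consist of those $\zeta\in\Lambda$ for which $\rho(\cR^j\zeta)=[a_j,a_{j+1},\dots]$ for all $j\in\bbZ$. Lemma~\ref{lem:bounds}(ii) and a diagonal argument give the following statement.
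\begin{itemize}
\item[($*$)] If the maps $f_k$ lie in a compact family and $\rho(f_k)=[a_{-k},a_{-k+1},\dots]$, then every subsequence of $\cR^kf_k$ has a limit point in $\Lambda_{\mathbf a}$.
\end{itemize}
Taking $f_k=m+t_k$ with suitable $t_k$, we see that $\Lambda_{\mathbf a}$ is not empty.

Next, $\Lambda_{\mathbf a}$ is finite. Cover $\Lambda$ by $M$ sets, so small that two points of one set with the same rotation number lie on one local stable manifold. Applying $\cR_\alpha^n$ to the induced cover of $\cR^{-nN}\Lambda_{\mathbf a}$, we cover $\Lambda_{\mathbf a}$ by $M$ sets whose diameters tend to $0$. So it has at most $M$ points.

Suppose that it contains two different points $\zeta,\zeta'$. Glue $\cR^{-k}\zeta$ and $\cR^{-k}\zeta'$ into circle maps $\psi_0\circ m$ and $\psi_1\circ m$. Join these by the path
$$f_{k,s}=\bigl((1-s)\psi_0+s\psi_1+t(s)\bigr)\circ m,\qquad0\le s\le1,$$
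where $t(s)$ keeps the rotation number constant. By (M), $t(s)$ is unique and continuous. All the maps $f_{k,s}$ lie in one compact family. For large $k$, the pairs $\cR^kf_{k,s}$ form a path from $\zeta$ to $\zeta'$, continuous in the uniform metric. So we can choose $s_k$ such that $\cR^kf_{k,s_k}$ stays at a fixed positive distance from the finite set $\Lambda_{\mathbf a}$. This contradicts ($*$).

The coding map from $\Lambda$ to $\{1,\dots,B\}^\bbZ$ is thus a continuous bijection between compact spaces, and it conjugates $\cR$ to the shift.
\end{proof}

As in \cite{GY}, the distance in Theorem~\ref{main2} compares analytic continuations to a slit neighborhood. We take the uniform distance between the functions $\eta(x)$, $\xi(-bx)$ of the two pairs on $U_s\setminus(-\infty,0]$, where $s=s(A)>0$ is small.

\begin{proof}[Proof of Theorem~\ref{main2}]
Suppose first that $\zeta$ is pure. By Lemma~\ref{lem:bounds}(i), $\cR^n\zeta\in\cK$ for large $n$. Both components of any limit point of $(\cR^n\zeta,\cR^n\zeta')$ belong to the same $\Lambda_{\mathbf a}$, and hence coincide. So $\|\cR^n\zeta-\cR^n\zeta'\|\to0$ in $\bM$. By Theorem~\ref{main1}(iii), for all large $n$ the pair $\cR^n\zeta$ lies on the local stable manifold of $\cR^n\zeta'$. The convergence is therefore exponential, at a rate depending only on $\alpha$ and $B$.

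For general $\zeta$, the gluing of \S\ref{sec:glue}, with $h=-\frac2\pi\arctan\phi$ near $0$, shows that the real bounds still apply. So a sufficiently deep return pair lies in the domain of $\phi$, and conjugation by $\phi$ makes it pure. The subsequent renormalizations of $\zeta$ are conjugate to those of this pure pair by maps $\phi(\eps x)/\phi(\eps)$, where $\eps\to0$ at a uniform exponential rate. These maps equal $x+O(\eps)$ on bounded subsets of $\bbC$. Thus all the analytic factors of the two sequences of pairs approach each other exponentially on fixed complex neighborhoods, and hence in every $C^k$ norm. This implies the stated estimate.
\end{proof}

\subsection{Proof of universality (Theorem \ref{main3})}
Let $\zeta_*\in\Lambda$ be the periodic pair with rotation number $\rho$. Take $N=pM$ with $M$ large, so that $\cR_\alpha\zeta_*=\zeta_*$, and let $\mu\in\bbR$ be the unstable eigenvalue. Renormalize $f_t$ in the coordinate $\phi_t$ a fixed large number $pl$ of times. For small $t$ we get a $C^1$ curve $\zeta(t)$ in $\bM$, and by \S\ref{sec:attractor} the point $\zeta(0)$ lies on the local stable manifold of $\zeta_*$.

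\smallskip
\emph{Step 1: transversality.} Let $f=f_0$. Let $I$ be $I_{n-1}$ or $I_n$, with return time $q$. By the chain rule and the real bounds, on $I$ we have
\begin{equation}\label{eq:positive}
\frac{\partial_tf_t^q|_{t=0}}{|I_n|}\asymp\sum_{j=1}^q\frac1{|f^j(I)|}\asymp\Theta_n,\qquad\Theta_n=\sum_{J\in\cP_n}\frac1{|f(J)|}\to\infty.
\end{equation}
The second comparison holds because atoms of both kinds occur among any $B+2$ consecutive ones. Let $V_n$ be the variation at $t=0$ of the $n$-th return pair in the coordinate $\phi_t$, with the rescaling factor frozen at $t=0$. The variation of $\phi_t$ contributes $O(1)$ to it. So all values of both components of $V_n$ have the same sign and have modulus $\asymp\Theta_n$. Hence the derivative of $b$ at level $n$ also has modulus $\asymp\Theta_n$. It is unbounded, so the curve $\zeta(t)$ is transverse to the stable manifold.

\smallskip
\emph{Step 2: the limit family.} Choose local analytic coordinates $(y,z)$ at $\zeta_*$ in which the stable manifold is $y=0$, the unstable manifold is $z=0$, and $\cR_\alpha(y,0)=(\mu y,0)$. In an adapted norm, $\cR_\alpha$ contracts $\|z\|$ and multiplies $y$ by $\mu(1+O(\|z\|))$. Dominated convergence in the product of these factors shows that
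$$\omega_k(s)=\cR_\alpha^k\,\zeta(\mu^{-k}s)\longrightarrow\omega(s)=(\kappa s,0),\qquad\kappa\ne0,$$
uniformly on a small interval $|s|\le s_0$, and that $\omega_k'(0)\to\omega'(0)$.

By Step 1 the variations $\mu^{-k}V_{pl+Nk}$ are bounded. They differ from $\omega_k'(0)$ by multiples of the dilation field $\Gamma$. A limit of them differs from $\omega'(0)\ne0$ by a multiple of $\Gamma_{\zeta_*}$, so it is not zero. Its values are mutually commensurable, so it has a strict sign. Consequently, after conjugating by suitable dilations and decreasing $s_0$, both maps of $\omega(s)$ are strictly monotone in $s$, in the same direction.

\smallskip
\emph{Step 3: the endpoints.} By Theorem~\ref{main1}(iii), $\rho(\omega(\pm s_0))\ne\rho$. Let $j$ be so large that these two numbers lie outside the closure of the interval $Y$ of numbers which share their first $pj$ partial quotients with $\rho$. (The convention at the endpoints of $Y$ will not matter.) For large $k$, the interval $\mu^k\Delta_{l+j+Mk}$ equals $\{|s|<s_0:\rho(\omega_k(s))\in Y\}$. It contains a fixed neighborhood of $0$. We claim that its endpoints converge.

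If not, there is an open interval of $s$ on which $\rho(\omega_k(s))$ is infinitely often inside $Y$ and infinitely often outside. On that interval $\rho(\omega(s))$ is a rational endpoint of $Y$, and it can be changed by an arbitrarily small perturbation. So the displacement function of the corresponding iterate of $g_{\omega(s)}$ has a zero but does not change sign. A cycle through $0$ would attract from both sides. Hence the orbit of this zero avoids $0$, and the displacement is nonzero at $0$. By Step 2 the displacement does change sign for some nearby $s$, which is a contradiction.

Put $\delta=|\mu|^{1/M}$. We have shown that $\delta^k|\Delta_k|$ has a finite positive limit along each residue class modulo $M$. The same holds with $M+1$ in place of $M$, necessarily with the same $\delta$. Each class modulo $M$ meets each class modulo $M+1$, so all these limits coincide.\qed

\subsection{Proof of rigidity (Theorem \ref{main4})}
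De~Faria and de~Melo \cite[\S4]{FM1} showed that, for bounded type, exponential convergence of renormalizations implies rigidity. We recall the argument, which does not depend on the exponent. By \cite[Proposition 4.3]{FM1}, a homeomorphism which changes the ratio of the lengths of any two adjacent atoms of $\cP_n$ by $O(\lambda^n)$, with $\lambda<1$, is a $C^{1+\beta}$ diffeomorphism. Here $\beta$ depends only on $\lambda$, $B$ and the real bounds. We apply this to the conjugacy which fixes $0$.

Below, $\lambda<1$ and $C$ depend only on $\alpha$ and $B$, and $n,k$ are large. Two adjacent atoms of $\cP_{n+k}$ lie within distance $O(\lambda^k|J|)$ of one of the intervals $J=f^j(I)$ of \S\ref{sec:equation}, and have lengths $O(\lambda^k|J|)$. By the Koebe principle, pulling them back by $f^{j-1}$ changes their ratio by $O(\lambda^k)$. The endpoints of the resulting intervals are the images under $f$ of three points of the critical orbit. After rescaling, these points are at least $C^{-k}$ apart, and are reached from $0$ in at most $C^k$ iterations of $\cR^{n-2}f$. Grouping these iterations into return maps of levels $n-2,\dots,n+k$, we need at most $Ck$ steps, each with bounded derivative. By Theorem~\ref{main2} the rescaled positions for the two maps therefore differ by $O(C^k\lambda^n)$. After enlarging $C$, the two ratios differ by $O(\lambda^k+C^k\lambda^n)$. It remains to let $k$ be a small fixed fraction of $n+k$.\qed

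\subsection{Other models of renormalization}\label{sec:other}
The following observation is not used above. It shows that hyperbolicity does not depend on our choice of coordinates.

\begin{proposition}
Let $S$ be a real-symmetric analytic operator with compact differential in a Banach manifold, and let $\Lambda'$ be a compact invariant set. Let $\Phi$ be an analytic map from a neighborhood of $\Lambda'$ to $\bM$ which sends $\Lambda'$ homeomorphically onto $\Lambda$ and satisfies $\Phi\circ S=\cR_\alpha\circ\Phi$. Suppose that, for some $k$ and at each point of $\Lambda'$, the image of $D\Phi$ is not contained in $E^s$ and $\ker D\Phi\subset\ker DS^k$. Then $\Lambda'$ is uniformly hyperbolic for $S$, with a one-dimensional unstable direction.
\end{proposition}

\begin{proof}
The hyperplanes $D\Phi^{-1}(E^s)$ are continuous and invariant. The action on the quotient lines is conjugate to that of $D\cR_\alpha$, so it is expanding. The compactness argument which gave \eqref{eq:compact} now gives
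$$\|DS^{k+1}w\|\le\tfrac12\|w\|+C\|D\Phi(DS\,w)\|.$$
Hence the hyperplanes are uniformly contracted. The unstable line field is obtained as in \S\ref{sec:splitting}.
\end{proof}

\begin{remark}
The operator of \cite{GY} is built in this way, up to passing to an iterate. There $\Phi$ forms a first return pair in the coordinate $\phi$, and the later renormalizations are recovered from that pair by gluing a fundamental crescent. Adding a constant to the circle map gives a direction transverse to $E^s$, by \eqref{eq:positive}.
\end{remark}

\end{document}
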